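\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{sect}[theo]{}

\def\Br{\operatorname{Br}}
\def\NS{\operatorname{NS}}
\def\Pic{\operatorname{Pic}}
\def\Gal{\operatorname{Gal}}
\def\End{\operatorname{End}}
\def\DM{\operatorname{DM}}
\def\rk{\operatorname{rk}}
\def\tr{\operatorname{tr}}
\def\av{\operatorname{av}}
\def\ord{\operatorname{ord}}
\def\ov{\overline}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\H{{\rm H}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\P{{\bf P}}
\def\A{{\bf A}}
\def\one{{\bf 1}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cC{{\mathcal C}}
\def\cM{{\mathcal M}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}

\title[Finite-dimensional motives and Brauer groups]{Finite-dimensional
motives and the finiteness of Brauer groups over finite fields}
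\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We show that the Kimura--O'Sullivan conjecture on
the finite-dimensionality of Chow motives in characteristic $p$ implies the
rank one case of the Tate conjecture for divisors: for a smooth projective
variety over a finite field of characteristic $p$, the Galois invariants of the
geometric Brauer group cannot have $\ell$-corank one. We deduce that it also
implies the conjecture of Birch and Swinnerton-Dyer for all abelian varieties of
analytic rank one over global fields of characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite field of odd characteristic $p$, with algebraic closure $\ov k$
and Galois group $\Ga$. Let $X$ be a smooth, projective and geometrically integral
variety over $k$, and put $\ov X=X\times_k\ov k$. Skorobogatov and Zarhin
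\cite[Question 2]{SZ} asked whether $\Br(\ov X)^\Ga$ is finite, over any finitely generated
ground field, and proved finiteness theorems for abelian varieties and K3 surfaces.
Over $k$, and away from $p$, this is the Tate conjecture for divisors. For surfaces it is
equivalent to the conjecture of Birch and Swinnerton-Dyer for Jacobians over function
fields \cite{Tate,Milne}.

We fix a prime $\ell\ne p$. For a torsion abelian group $B$, the symbols $B(\ell)$ and
$B(\text{non-}p)$ stand for its $\ell$-primary part and its prime-to-$p$ part. Up to a finite
group, $\Br(\ov X)^\Ga(\ell)$ is isomorphic to $(\Q_\ell/\Z_\ell)^r$. We call $r$ its {\sl corank}. It is the
number of independent divisors that the Tate conjecture predicts and $X$ fails to have.

The first case to rule out is $r=1$. For an elliptic curve of analytic rank one the
required divisor is a Heegner point, see \cite{Ulmer,YZ,Qiu}. For a general variety we know no
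replacement for this construction. We show that the divisor can be obtained from a
conjecture that, on its face, only asserts that certain cycles vanish. A Chow motive with rational coefficients
is {\sl finite-dimensional} if it is the direct sum of a motive killed by an
exterior power and a motive killed by a symmetric power. Kimura and O'Sullivan
\cite{Kimura,Andre} conjectured the following.

\smallskip
\noindent $({\rm K}_p)$ {\it Every Chow motive over a field of characteristic $p$ is
finite-dimensional.}
\smallskip

Our two main results are as follows.

\begin{theo}\label{t1}
Assume $({\rm K}_p)$. Let $X$ be a smooth, projective and geometrically integral variety over $k$
such that $\Br(\ov X)^\Ga(\ell)$ has corank at most $1$. Then the Tate conjecture for divisors
holds for $X$, and the group $\Br(\ov X)^\Ga(\text{\rm non-}p)$ is finite.
\end{theo}

\begin{theo}\label{t2}
Assume $({\rm K}_p)$. Let $A$ be an abelian variety over a global field $K$ of characteristic $p$
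such that $\ord_{s=1}L(A,s)\le \rk A(K)+1$. Then $\ord_{s=1}L(A,s)=\rk A(K)$, the
Tate--Shafarevich group of $A$ is finite, and the formula of Birch and Swinnerton-Dyer holds for $A$.
In particular, this is so whenever $A$ has analytic rank one.
\end{theo}

\begin{rema}
These theorems fall short of answering the question of \cite{SZ} in two ways: they are
conditional, and they say nothing about corank greater than one. The only unproved
input is $({\rm K}_p)$. It is used over fields of transcendence degree at most two, and for auxiliary
varieties, so it would not be enough to know that the motive of $X$ is finite-dimensional. We do not assume the
standard conjectures or the semisimplicity of Frobenius.
\end{rema}

Over finite fields, finite-dimensionality has usually been used together with the Tate conjecture,
as in Kahn's work \cite{Kahn} on rational and numerical equivalence. Closer to our
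results is Milne's paper \cite{MilneL}, where the Tate conjecture for abelian varieties over finite fields
is derived from the standard conjecture of Lefschetz type, following the
deformation method of Andr\'e \cite{AndreM}.

Our proof has two parts. First we show that $({\rm K}_p)$ makes averaging over the monodromy group of a family an algebraic
operation. Here we use nearby cycles and weight complexes, as do Beilinson \cite{Be} and Bondarko \cite{Bo2}
under other hypotheses. Then we place $\H^2$ in a family with orthogonal monodromy
and lift the monodromy to the Clifford group. The lift comes from geometry, by a theorem of L.~Lafforgue.
Averaging the vanishing cycle of a nodal fibre makes Clifford multiplication
algebraic, and the divisor we want is extracted from the coefficients of Frobenius in the Clifford algebra.
What we construct is the determinant of a space of Tate classes. This is
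suggested by the Heegner--Drinfeld cycles of Yun and Zhang \cite{YZ}; Clifford algebras
occur in a related way in \cite{LW}.

By \cite{Tate,Milne}, Theorem \ref{t1} has the following consequence.

\begin{cor}
Assume $({\rm K}_p)$. If $X$ is a surface whose zeta-function has a pole of order at most
$\rk\NS(X)+1$ at $s=1$, then $\Br(X)$ is finite and the Artin--Tate formula holds.
\end{cor}

Section \ref{prel} contains the linear algebra, the facts about motives that we need, and
the averaging result. Theorems \ref{t1} and \ref{t2} are proved in Sections
\ref{s3} and \ref{s4}.

\section{Clifford algebras, motives and nearby cycles}\label{prel}

Put $\La=\ov\Q_\ell$. For a vector space $V$ of dimension $m$ we regard $\det V=\wedge^mV$ as a line in
$V^{\otimes m}$. If a Frobenius element acts on $V$, then $V_{(1)}$ denotes its generalized
eigenspace for the eigenvalue $1$.

Let $V$ be a non-degenerate quadratic space over $\La$, and let $C(V)$ be its Clifford algebra, in which
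$v^2=(v,v)$. We identify $C(V)$ with $\wedge V$ as a vector space, and write $\varphi_n$ for the component of
degree $n$ of $\varphi\in C(V)$. Every $f\in{\rm O}(V)$ has a {\sl lift}, unique up to a scalar. This is an invertible
element $\varphi\in C(V)$, even or odd according as $\det f$ is $1$ or $-1$, such that
$\varphi v\varphi^{-1}=\det(f)f(v)$ for $v\in V$. The reflection in a vector $\delta$ has lift $\delta$.
Our first lemma is classical.

\begin{lem}\label{cliff}
Let $\varphi$ be a lift of $f$, and let $N$ be the generalized eigenspace of $f$ for the eigenvalue $-1$,
of dimension $m$. Then the orthogonal projection $V\to N$ sends $\varphi_m$ to a generator of $\det N$.
\end{lem}

\begin{proof}
Let $\iota_v$ be the contraction with $v$. We have $v\varphi=v\wedge\varphi+\iota_v\varphi$ and
$\det(f)\varphi v=v\wedge\varphi-\iota_v\varphi$. Hence
$$(fv-v)\wedge\varphi+\iota_{fv+v}\varphi=0\quad\text{for all }v\in V.$$
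If $f+1$ is invertible, the lowest non-zero component of $\varphi$ is killed by all contractions, so it has
degree $0$. If $f-1$ is invertible, the highest non-zero component is killed by all exterior
multiplications, so it has degree $\dim V$. In general $V=N\oplus N^\perp$ and
$\varphi=\varphi'\wedge\varphi''$, where $\varphi'$ and $\varphi''$ lift the restrictions of $f$ to $N$ and $N^\perp$.
The projection of $\varphi_m$ is $\varphi''_0\varphi'_m$, and both factors are non-zero.
\end{proof}

\begin{sect}\label{mot}
Let $\DM(S)$ be the category of constructible \'etale motives with rational coefficients over $S$, with its six
operations and $\ell$-adic realization \cite{Ay1,Ay2}. For a motive $M$ over a field, $\H(M)$ is the
graded $\La$-vector space given by the realization, and $|M|$ is its total dimension. We write $h(Z)$ for the
cohomological motive of a variety $Z$, and put $M\langle n\rangle=M(n)[2n]$. A cohomology class is
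{\sl algebraic} if it is a $\La$-linear combination of classes of cycles.

These categories carry the Chow weight structure \cite{Bo1,He}. The functors $f^*,f_!$ preserve weights $\le0$, and
$f^!,f_*$ preserve weights $\ge0$. If $f$ is proper with regular source, then $f_*\one$ has weight $0$.
Over a field, the motives of weight $0$ are the Chow motives. Over a perfect field there is an exact symmetric monoidal
functor, the weight complex, from $\DM$ to the bounded homotopy category of Chow motives. It is the
identity on Chow motives \cite{Bo1,Aoki}.

{\it For the rest of the paper we assume $({\rm K}_p)$.} This has the following consequences for Chow motives
\cite{Kimura}, \cite[Sect. 3]{Andre}. Each $P$ is a sum $P^+\oplus P^-$ with
\begin{equation}\label{kim}
\wedge^{|P^+|+1}P^+=0,\qquad {\rm Sym}^{|P^-|+1}P^-=0.
\end{equation}
The numerically trivial endomorphisms of $P$ form a nilpotent ideal. Thus every numerical motive lifts to
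a Chow motive, uniquely up to isomorphism, and $|P|$ is defined for numerical motives too.
Numerical motives form a semisimple category \cite{Jannsen}. So every morphism $r$ of Chow motives is isomorphic to
${\rm id}_Q\oplus r'$ with $r'$ numerically trivial. Put $\nu(r)=|Q|$. Then $\nu(r)\le\rk\H(r)$. If equality holds,
then $\H(r')=0$, and there is a morphism $s$ with $\H(rsr)=\H(r)$.
\end{sect}

\begin{sect}\label{near}
Let $K=\kappa(t)$, where $\kappa$ is finite or algebraically closed. Let $x$ be a closed point of $\P^1_\kappa$ with uniformizer $\pi$,
and choose a place of $\ov K$ above $x$. Ayoub's nearby cycles
(\cite[Ch. 3]{Ay1}, \cite[Sect. 10, 11]{Ay2}, see also \cite{BGV}) give an exact symmetric monoidal functor
$$\Psi_x:\DM(\ov K)\longrightarrow\DM(\ov\kappa)$$
and a monoidal isomorphism $\H(\Psi_xM)\cong\H(M)$. There is a relative version $\Psi$, for schemes
over the local ring at $x$ or over a finite extension of it. It commutes with proper direct images, with smooth inverse images, and with tensoring by
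dualizable motives on the total space. We use three further properties.

(a) Let $\cY$ be a proper flat model of $Y$ with geometric special fibre $Y_0$, and let $U\subset Y_0$ be an open subset along which
$\cY$ is smooth over the base. There are morphisms $h(Y_0)\to\Psi_xh(Y)\to h(U)$ inducing the usual maps on cohomology. They are
isomorphisms if $U=Y_0$. In particular, $\Psi_x$ is the identity on motives coming from $\ov\kappa$.

(b) For the curve $ab=\pi$, the cone of $\one\to\Psi(\one)$ is $\one(-1)[-1]$, supported at the node of the special fibre.

(c) Let $\kappa$ be finite, and let $M$ be defined over $K$. The action of the Weil group at $x$ in the Weil--Deligne representation attached to
$\H(M)$ is induced by automorphisms of $\Psi_xM$.

To see (c), recall that $\Psi_xM=i^*j_*(M\otimes{\mathcal Log})$, computed over a sufficiently large finite Galois extension of the
strict henselization. The logarithm motive ${\mathcal Log}$ is built from the Kummer motive of $\pi$, and so is defined over $K$.
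Hence the Weil group acts semilinearly on $\Psi_xM$. Pull-back by Frobenius is canonically the identity, on motives as on \'etale sheaves, so this action can be
made linear. The realization of the same formula is the standard construction of the Weil--Deligne representation.

The operators in (c) include a geometric Frobenius element $F_x$ of the decomposition group, which we fix. They also include the
semisimple part of the action of each element of inertia.

We call a class in $\H^0(M)$ {\sl motivic at $x$} if it is a $\La$-linear combination of realizations of morphisms
$\one\to\Psi_xM$. This applies to endomorphisms of $\H(M)$ of degree $0$, viewed in $\H^0(M\otimes M^\vee)$.
Algebraic classes are motivic at every point. Tensor products and contractions of classes motivic at $x$ are again motivic at $x$.
\end{sect}

\begin{prop}\label{split}
Let $\cX$ be a smooth projective variety over an algebraically closed field $\Omega$ of characteristic $p$, and let $f:\cX\to\P^1$ be a morphism.
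Suppose that $\cM=f_*\one$ is dualizable near a point $z\in\P^1(\Omega)$. Then $h(\cX_z)$ is a Chow motive. If
$r:h(\cX)\to h(\cX_z)$ is the restriction, there is a morphism $s$ with $\H(rsr)=\H(r)$.
\end{prop}

\begin{proof}
Choose a coordinate $u$ on $\P^1$ vanishing at $z$. Put $P=h(\cX)$ and $P_0=h(\cX_z)=z^*\cM$.
Since $\cM$ is dualizable near $z$, we have $z^!\cM=P_0\langle-1\rangle$. Hence $P_0$ has weight $0$.

Let $\cC\to\A^1$ be the family of projective conics with affine equation $ab=t$, mapped to $\P^1$ by
\begin{equation}\label{conic}
u=a+b,\qquad\text{so that}\qquad (a-b)^2=u^2-4t.
\end{equation}
Let $M$ be the direct image to ${\rm Spec}\,\Omega(t)$ of the pull-back of $\cM$ to the generic conic. The branch points of $u$ on this conic
are transcendental over $\Omega$, so $\cM$ is dualizable near them. Thus $u^*\cM=u^!\cM$ on the generic conic, and
$M$ is a Chow motive.

Let us compute $\Psi_0M$. The special conic consists of two copies of $\P^1$ glued at $z$. The natural map
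$u^*\cM\otimes\Psi(\one)\to\Psi(u^*\cM)$ is an isomorphism. Near the node this holds because $\cM$ is dualizable. Elsewhere it holds because
$\cC\to\P^1\times\A^1$ is \'etale and $\cX\times\A^1$ is smooth over $\A^1$. By \ref{near}(b) we obtain distinguished triangles
$$P_0\langle-1\rangle\stackrel{\partial}{\longrightarrow}R\longrightarrow\Psi_0M,\qquad
R\longrightarrow P\oplus P\xrightarrow{(r,-r)}P_0.$$
Let $g$ be the composition of $\partial$ with $R\to P\oplus P$. Then $\rk\H(\partial)\ge\rk\H(g)\ge\nu(g)$, so
\begin{equation}\label{upper}
|M|=|\Psi_0M|\le 2|P|+2|P_0|-2\rk\H(r)-2\nu(g).
\end{equation}

The weight complex of $\Psi_0M$ is $P_0\langle-1\rangle\to P\oplus P\to P_0$, with differentials $g$ and $(r,-r)$.
Modulo numerical equivalence it is the sum of its shifted homology objects. Their total dimension is
\begin{equation}\label{num}
2|P|+2|P_0|-2\nu(r)-2\nu(g).
\end{equation}
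We claim that this number is at most $|M|$. Write $M=M^+\oplus M^-$ as in (\ref{kim}). Lift the numerical homology objects of the weight complex of
$\Psi_0M^+$ to Chow motives $Q_i$. Our functors are symmetric monoidal, so
$\wedge^{|M^+|+1}\big(\bigoplus Q_i[-i]\big)$ is a sum of shifts of Chow motives that are numerically zero. It is therefore zero. Taking cohomology we
get $\sum|Q_i|\le|M^+|$. The same argument with symmetric powers applies to $M^-$, and the claim follows.

Comparing (\ref{upper}) with (\ref{num}) we find $\nu(r)\ge\rk\H(r)$, and we conclude by \ref{mot}.
\end{proof}

From now until the end of Section \ref{s3} we put $K=k(t)$ and $L=\ov k(t)$. Their absolute Galois groups are denoted by $G$ and $G^0$.
For a semisimple $G^0$-module, $\av$ is the equivariant projection onto the invariants.

\begin{cor}\label{aver}
Let $M$ be a Chow motive over $L$. If $\xi\in\H^0(M)$ is motivic at some point, then $\av(\xi)$ is algebraic over $L$.
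\end{cor}

\begin{proof}
We can take $M=h(Z)\langle n\rangle$ with $Z$ smooth, projective and connected. By \cite{dJ}, a projective model of $Z$ over $\P^1$ has an alteration $\cX$ which is
smooth and projective over $\ov k$. Let $\cX_\eta$ be its generic fibre. Then $h(Z)$ is a direct summand of $h(\cX_\eta)$, so we can replace
$M$ by $h(\cX_\eta)\langle n\rangle$. Put $P=h(\cX)\langle n\rangle$. By the decomposition theorem \cite{BBD}, the $G^0$-module $\H(M)$ is semisimple,
and the restriction $r:P_L\to M$ maps $\H(P)$ onto $\H(M)^{G^0}$.

Constructible motives are dualizable over a dense open set. Thus Proposition \ref{split} applies to $\cX$ over $\Omega=\ov K$, with $z$ the tautological point $t$.
We get $s:M\to P$ over $\ov K$ with $\H(rsr)=\H(r)$. Purely inseparable extensions do not change Chow groups with rational coefficients. So, on replacing $s$
by the mean of its conjugates, we can assume that it is defined over $L$. Then $\H(rs)$ is a $G^0$-equivariant projector onto the invariants, and
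so equals $\av$.

If $\xi$ is motivic at $x$, then so is $s(\xi)$. As $\Psi_xP=P$, the class $s(\xi)$ is algebraic over $\ov k$.
Hence $rs(\xi)$ is algebraic over $L$.
\end{proof}

\begin{lem}\label{node}
Let $\cY\to\A^1_k$ be a projective family of surfaces with smooth generic fibre $Y$. Suppose that the geometric fibre at $y$ has a single singular point,
which is an ordinary double point and a smooth point of $\cY$. Then some element $\tau$ of the inertia group at $y$ acts on $\H^2(Y_{\ov K},\La(1))$ as the reflection in a
vector $\delta$ that is motivic at $y$.
\end{lem}

\begin{proof}
By the Picard--Lefschetz formula \cite[XV]{SGA7}, inertia acts through its quotient of order two, by a reflection. Extend the constants to $\ov k$.
Near the singular point we have $t-y=q(x_1,x_2,x_3)+\cdots$, where $q$ is a non-degenerate quadratic form. Put $t-y=v^2$ and blow up the singular point.
The new special fibre is reduced. It consists of the resolved surface and the quadric $Q:q=v^2$, meeting along the conic $v=0$.

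The line bundle ${\mathcal O}(1,-1)$ on $Q$ is trivial on this conic, so it can be glued to the trivial bundle on the other component. Let $\delta$ be the specialization of the
Chern class of the resulting bundle. It is motivic at $y$ by \ref{near}(a), and $(\delta,\delta)=-2$. The substitution $v\mapsto-v$ exchanges the rulings of $Q$, so it sends $\delta$ to $-\delta$.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s3}

\begin{sect}\label{laff}
By a representation of $G$ we mean a continuous finite-dimensional representation over $\La$, unramified at all but finitely many places. We need the following consequence of
Lafforgue's work \cite[Thm. VI.9, Thm. VI.27]{Laf}.

\smallskip
{\it Every irreducible representation $\sigma$ of $G$ has a twist by a character of $\Ga$ that is a subquotient of
$\H^*(Z_{\ov K},\La)$ for a smooth projective variety $Z$ over $K$.}
\smallskip

Indeed, after a twist $\det\sigma$ has finite order. Then a Tate twist of $\sigma\boxtimes\sigma^\vee$ occurs in the cohomology with compact supports of a moduli stack of shtukas with two legs.
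One fixes the second leg at a general closed point, and passes to smooth projective varieties by alterations and induction on dimension.
\end{sect}

\begin{prop}\label{key}
Let $Y$, $y$, $\tau$, $\delta$ be as in Lemma $\ref{node}$. Let $H\subset\H^2(Y_{\ov K},\La(1))$ be a $G$-submodule which contains $\delta$ and is
irreducible as a $G^0$-module. Let $x\in\P^1(k)$, and define $H_{(1)}$ using $F_x$. Then $\det H_{(1)}$ is motivic at $x$.
\end{prop}

\begin{proof}
The cup-product on $H$ is non-zero, hence non-degenerate. Let $e_1,\dots,e_b$ be an orthonormal basis of $H$. Let $\rho:G\to{\rm O}(H)$ be the action, and put
$\varepsilon=\det\rho$. The character $\varepsilon$ is the realization of an Artin motive, which is trivial over $\ov K$. Thus we can identify the vector spaces
$H\otimes\varepsilon$ and $H$ in a way that preserves motivic classes at every point.

Let $\sigma$ be a representation of $G$ that is semisimple on $G^0$, and let $\tau_\sigma$ be the semisimple part of $\sigma(\tau)$. Define $c_i\in\End(\sigma)$ by
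$$\av(\delta\otimes\tau_\sigma)=\sum e_i\otimes c_i\quad\text{in}\quad (H\otimes\varepsilon)\otimes\End(\sigma).$$
With $m=\dim H_{(1)}$ we put
\begin{equation}\label{phi}
\Phi(\sigma)=\sum_{i_1,\dots,i_m}\tr\big(c_{i_1}\cdots c_{i_m}\sigma(F_x)\big)\,e_{i_1}\wedge\dots\wedge e_{i_m}\ \in\ \wedge^mH.
\end{equation}
The projection $\av$ commutes with $G^0$-equivariant maps. Therefore the $c_i$ preserve all subrepresentations of $\sigma$, and induce the corresponding
operators on subquotients. It follows that $\Phi$ is additive in exact sequences. Twisting $\sigma$ by a character of $\Ga$ multiplies $\Phi(\sigma)$ by a non-zero scalar.

\smallskip
We first show that {\sl $\Phi(\sigma)$ is motivic at $x$}. By the previous remarks and \ref{laff}, we can assume that $\sigma$ is a composition factor of
$W=\H^*(Z_{\ov K},\La)$, where $Z$ is smooth and projective over $K$. We need an algebraic operator that isolates $\sigma$.

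Let $\gamma\in G$ lift a topological generator of $\Ga$, and let $\sigma'$ be a composition factor of $W$. Conjugation by $\gamma$ is an automorphism of the
semisimple algebra $\End_{G^0}(\sigma')$ that fixes only the scalars. So it permutes the simple factors transitively. These factors are
one-dimensional, because every automorphism of a larger matrix algebra fixes a non-scalar element. Hence some power $\gamma^n$ acts trivially on
$\End_{G^0}(\sigma')$ for all $\sigma'$. For a place $z$ of good reduction of $Z$ put
$$a_z=\frac1n\sum_{j=0}^{n-1}\gamma^j\av(F_z)\gamma^{-j}\ \in\ \End(W).$$
The endomorphism $F_z$ is motivic at $z$, so $a_z$ is algebraic by Corollary \ref{aver}. It preserves all subrepresentations of $W$.
On $\sigma'$ it commutes with $G$, and so acts as the scalar $\tr\sigma'(F_z)/\dim\sigma'$. By Chebotarev's theorem and the independence of characters,
these scalars distinguish non-isomorphic factors as $z$ varies. Thus some polynomial $a$ in the $a_z$ acts as $1$ on the factors isomorphic to $\sigma$,
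and as $0$ on the others.

The class $\delta\otimes\tau_W$ is motivic at $y$, by Lemma \ref{node} and \ref{near}(c). By Corollary \ref{aver} its average is algebraic, hence motivic at $x$.
The endomorphism $F_x$ of $W$ is motivic at $x$ by \ref{near}(c). Now form the expression (\ref{phi}) for $W$, using $aF_x$ in place of $F_x$ and the graded trace in place of the trace.
The result is obtained from motivic classes by tensor products, contractions and permutations of factors, so it is motivic at $x$. All the copies of $\sigma$ in $W$ have the same weight, and so lie
in the same degree. The result is therefore a non-zero multiple of $\Phi(\sigma)$. This proves our assertion.

\smallskip
It remains to choose $\sigma$. Let $\rho':G\to{\rm O}(H)$ be the twist of $\rho$ by the quadratic character of $\Ga$. It agrees with $\rho$ on $G^0$, and $\rho'(F_x)=-\rho(F_x)$.
The obstruction to lifting $\rho'$ to ${\rm Pin}(H)$ lies in $\H^2(G,\Z/2)$. By a theorem of Tate $\H^2(G,\Q/\Z)=0$, see \cite[Thm. 4]{Serre1}. Hence $\rho'$ lifts to a continuous homomorphism
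$$\tilde\rho:G\longrightarrow\mu\cdot{\rm Pin}(H)\subset C(H)^\times,$$
where $\mu\subset\La^\times$ is a finite group. Let $\sigma$ be $C(H)$, with $G$ acting by left multiplication through $\tilde\rho$. The map $\mu\cdot{\rm Pin}(H)\to{\rm O}(H)$
has finite kernel, so $\sigma$ is unramified almost everywhere and semisimple on $G^0$.

Left multiplication is a $G^0$-equivariant embedding $H\otimes\varepsilon\to\End(\sigma)$. Since $\tilde\rho(\tau)$ lifts a reflection, $\tau_\sigma$ is the left multiplication by a non-zero multiple of $\delta$.
By Schur's lemma, $\av(\delta\otimes\delta)=-\frac2b\sum e_i\otimes e_i$. Thus $c_i$ is the left multiplication by $\lambda e_i$, for one scalar $\lambda\ne0$.
The trace of the left multiplication by $\psi\in C(H)$ is $2^b\psi_0$. Hence $\Phi(\sigma)$ is a non-zero multiple of $\varphi_m$, where $\varphi=\tilde\rho(F_x)$.
So $\varphi_m$ is motivic at $x$.

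The orthogonal projection $H\to H_{(1)}$ is a polynomial in $F_x$, and so preserves motivic classes. We conclude by applying Lemma \ref{cliff} to $f=-\rho(F_x)$.
\end{proof}

\begin{rema}\label{easy}
(i) An extension of $k$ of sufficiently large prime degree changes neither the invariants of Frobenius nor the subspace $V_{(1)}$, for a given $\Ga$-module $V$.
Over such an extension one can find a rational point in any given non-empty open subset of a Grassmannian. In particular, one can find Lefschetz pencils \cite[XVII]{SGA7} with smooth rational fibres.

(ii) Let $V'$ and $V''$ be non-degenerate orthogonal subspaces of $\H^2(\ov S,\La(1))$, where $S$ is a smooth projective surface. If two of the lines $\det V'$, $\det V''$, $\det(V'\oplus V'')$ are
algebraic on the corresponding powers of $\ov S$, then so is the third. Indeed, it is their exterior product or their contraction.
\end{rema}

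\begin{lem}\label{surf}
Let $S$ be a smooth, projective and geometrically integral surface over $k$. Then $\det\H^2(\ov S,\La(1))_{(1)}$ is algebraic.
\end{lem}

\begin{proof}
By Remark \ref{easy} we can extend $k$ and blow up the base points of a Lefschetz pencil of large degree. We then have a fibration $f:S\to\P^1$, and $R^1f_*\La$ is geometrically the sum of a constant sheaf and a
non-zero irreducible middle extension sheaf $\cV$. The singular points of $\cV$ are the critical values of $f$, see \cite[Sect. 4.2, 4.3]{De}.
Fix a critical value $c$. Choose the coordinate $u$ so that $0$, $\infty$ and $-c$ are not critical; this excludes only finitely many choices of $\infty$ and of the origin.
Put $D=f^{-1}(0)$ and $U=S\setminus D$.

Let $\cY=S\times_{\P^1}\cC$, where $\cC$ is the family of conics (\ref{conic}). Its generic fibre $Y$ is the smooth double cover $w^2=u^2-4t$ of $S_K$.
Let $H\subset\H^2(Y_{\ov K},\La(1))$ be the anti-invariant part for the covering involution. We check that Proposition \ref{key} applies to $H$.

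The fibre of $\cY$ at $y=c^2/4$ has one singular point, which lies over the node of $f^{-1}(c)$. In local coordinates with $u-c=x_1x_2$, the equation of $\cY$ is
$$4(t-y)=2cx_1x_2-w^2+x_1^2x_2^2,$$
so Lemma \ref{node} applies. The involution $w\mapsto-w$ exchanges the rulings of the quadric $Q$ in the proof of that lemma. Hence $\delta\in H$.

The conic is rational, so constant sheaves contribute nothing to $H$ in the Leray spectral sequence. Thus $H(-1)$ is the first cohomology group of $\P^1$ with coefficients in the middle extension of the
quadratic twist of $\cV$ by $u^2-4t$. Let $\cV'$ be the direct image of $\cV$ under $u\mapsto u^2/4$. It is irreducible, since $\cV$ is singular at $c$ and not at $-c$.
By the projection formula, $H$ is geometrically the generic stalk of the middle convolution of $\cV'$ with the quadratic Kummer sheaf. Middle convolution preserves irreducibility
\cite[Sect. 2.8, 2.9, 3.3]{Katz}, so the $G^0$-module $H$ is irreducible. We conclude that $\det H_{(1)}$ is motivic at $x=0$.

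The fibre of $\cY$ at $0$ consists of two copies of $S$, both defined over $k$, crossing normally along $D$. The anti-invariant part of its cohomology is $\H^*_c(\ov U,\La)$. The sequence of vanishing cycles gives an exact sequence
$$\H^2_c(\ov U,\La(1))\longrightarrow H\longrightarrow\H^1(\ov D,\La).$$
The last term has weight $1$. The part of weight $0$ of the first term is $D^\perp\subset\H^2(\ov S,\La(1))$. The first map multiplies cup-products by $2$, and the cup-product is non-degenerate on the part of weight $0$ of $H$.
So that part is $D^\perp/\La D$. We identify it with the orthogonal complement $V\subset\H^2(\ov S,\La(1))$ of $D$ and an ample class defined over $k$. Then the map $H\to\H^2(\ov U,\La(1))$ of \ref{near}(a) sends
$H_{(1)}$ isomorphically onto the image of $V_{(1)}$.

Let $m=\dim V_{(1)}$. Motivic classes on the smooth variety $\ov U^m$ are algebraic, and cycles extend to $\ov S^m$. So there is an algebraic class on $\ov S^m$ whose restriction to $\ov U^m$ agrees with that of a generator of $\det V_{(1)}$.
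The K\"unneth projectors of a surface are algebraic, hence so is the orthogonal projector $e$ of $\H^*(\ov S,\La(1))$ onto $V$. It kills the kernel of the restriction to $\ov U$. Applying $e^{\otimes m}$ we see that
$\det V_{(1)}$ is algebraic. The lemma follows from Remark \ref{easy}(ii).
\end{proof}

\begin{proof}[End of proof of Theorem $\ref{t1}$]
We can assume that $d=\dim X\ge2$. By Remark \ref{easy}(i) we can also assume that there is a chain $X=X_d\supset\dots\supset X_2=S$, in which each $X_i$ is a smooth rational fibre of a Lefschetz pencil on $X_{i+1}$.
The Lefschetz theorems give an orthogonal decomposition
$$\H^2(\ov S,\La(1))=\H^2(\ov X,\La(1))\oplus E,$$
where $E$ is the vanishing cohomology of the pencil on $X_3$, and $E=0$ if $d=2$. If $E\ne0$, then it is irreducible under $G^0$ and contains the vanishing cycles \cite[Sect. 4.3]{De}.
So $\det E_{(1)}$ is algebraic, by Proposition \ref{key} and \ref{near}(a).

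By the Hodge index theorem on $S$, the subspace $\NS(\ov X)\otimes\La$ is non-degenerate. Let $T$ be its orthogonal complement in $\H^2(\ov X,\La(1))$.
The Kummer sequence identifies $T$ with $T_\ell(\Br(\ov X))\otimes\La$, so $\dim T^\Ga$ is the corank of $\Br(\ov X)^\Ga(\ell)$. By Lemma \ref{surf} and Remark \ref{easy}(ii), the line $\det T_{(1)}$ is
algebraic on a power of $\ov S$.

Suppose that $\dim T^\Ga=1$, and let $F\in\Ga$ be the Frobenius element. The alternating form $\omega(\alpha,\beta)=(F\alpha,\beta)-(\alpha,F\beta)$ is given by an algebraic correspondence on $S$.
Its radical on $T_{(1)}$ is $T^\Ga$. Hence $\dim T_{(1)}=2n+1$ for some $n$, and the contraction of $\det T_{(1)}$ with $\omega^n$ is the line $T^\Ga$.
Thus a generator $\xi$ of $T^\Ga$ is algebraic on $\ov S$.

Assume that $\xi$ is algebraic on $\ov X_i$, where $2\le i<d$. Its restriction to the generic fibre of the pencil on $X_{i+1}$ is $G^0$-invariant, and is motivic at the point corresponding to $X_i$.
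By Corollary \ref{aver} it is a linear combination of divisors on the generic fibre over $L$. These divisors extend to the total space of the pencil. The exceptional divisor restricts to the hyperplane class on the fibres, and
$\H^2(\ov X_{i+1},\La(1))$ injects into the cohomology of the generic fibre. Hence $\xi$ is algebraic on $\ov X_{i+1}$. By induction, $\xi\in\NS(\ov X)\otimes\La$. This is absurd, since $\xi$ is a non-zero element of $T$.

Therefore $T^\Ga=0$, which is the Tate conjecture for divisors on $X$. The characteristic polynomial of $F$ on $T$ has rational coefficients, is independent of $\ell$, and does not vanish at $1$.
So the $\Ga$-invariants of the divisible part of $\Br(\ov X)(\ell')$ are finite for every $\ell'\ne p$, and zero for all but finitely many $\ell'$.
The quotient of $\Br(\ov X)(\ell')$ by its divisible part is the torsion of $\H^3(\ov X,\Z_{\ell'}(1))$, which has the same two properties \cite{Gabber}.
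\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s4}

In this section $K=k(B)$, where $B$ is a smooth, projective and geometrically integral curve. We write $G$ and $G^0$ for the absolute Galois groups of $K$ and $\ov k(B)$.

\begin{lem}\label{sec}
Let $A$ be a non-zero abelian variety over $K$. There is a smooth, geometrically integral closed subvariety $W\subset A$ of dimension at most $2$ such that the restriction gives isomorphisms
$$\H^1(\ov A,\La)\cong\H^1(\ov W,\La),\qquad \H^2(\ov A,\La)^{G^0}\cong\H^2(\ov W,\La)^{G^0}.$$
\end{lem}

\begin{proof}
If $\dim A\le2$, take $W=A$. Otherwise choose a smooth threefold in $A$ that is a complete intersection of very ample divisors. On it choose a Lefschetz pencil over $K$ whose vanishing cohomology $E$ has dimension greater than $1$.
The monodromy of the pencil acts irreducibly on $E$. By Hilbert's irreducibility theorem for $\ell$-adic Lie groups \cite[Sect. 10.6]{Serre2}, there is a smooth member $W$ over $K$ for which $G$ acts irreducibly on $E$.
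The submodule $E^{G^0}$ is not the whole of $E$, since $G/G^0$ is abelian. So it is zero, and the Lefschetz theorems give the result.
\end{proof}

\begin{proof}[End of proof of Theorem $\ref{t2}$]
Take $W$ as in Lemma \ref{sec}. By resolution of singularities in dimension at most three \cite{CP}, it is the generic fibre of a morphism $f:\cW\to B$ with $\cW$ smooth and projective over $k$.
Let $j:U\to B$ be an affine open subset over which $f$ is smooth, and let $R$ be the restriction of $R^1f_*\La$ to $U$. Let $V\subset\H^2(\ov\cW,\La(1))$ be spanned by the components of the fibres.
Taking the part of weight $0$ in the Leray spectral sequence over $\ov U$, we obtain an exact sequence of $\Ga$-modules
\begin{equation}\label{leray}
0\to\H^1(\ov B,j_*R)(1)\to\H^2(\ov\cW,\La(1))/V\to\H^2(\ov W,\La(1))^{G^0}\to0.
\end{equation}

The multiplicity of the Frobenius eigenvalue $1$ in the first term is $\ord_{s=1}L(A,s)$. By Zarhin's theorems \cite{Z75,Z76}, the $G$-module $\H^2(\ov A,\La(1))$ is semisimple, and its invariants are spanned by divisors.
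In view of Lemma \ref{sec}, the multiplicity of $1$ in the last term of (\ref{leray}) is therefore $\rk\NS(\ov W)^G$.

Since $k$ is finite, the divisors on $\cW$ span a subspace of the middle term of dimension
$$\rk\Pic(W)=\rk A(K)+\rk\NS(\ov W)^G.$$
Here we use that the Picard variety of $W$ is isogenous to $A$. It follows that the multiplicity of the eigenvalue $1$ in $T_\ell(\Br(\ov\cW))\otimes\La$ equals $\ord_{s=1}L(A,s)-\rk A(K)$.
By assumption it is at most $1$, so it is $0$ by Theorem \ref{t1}. This proves the equality of ranks. By the theorem of Kato and Trihan \cite{KT}, that equality implies the finiteness of the Tate--Shafarevich group and the formula for the leading term.
\end{proof}

\end{document}
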